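\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sk}{\mathcal{S}(\kappa)}
\renewcommand{\Re}{\operatorname{Re}}
\def\le{\leqslant}
\def\ge{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem*{examples}{Examples}
\numberwithin{equation}{section}

\begin{document}

\title[Dimension-free Bernstein and Jackson inequalities]
{Dimension-free Bernstein and Jackson inequalities with nondoubling weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that
$$
\|\nabla P_n\|_{L_p(\omega)}\le e\sqrt{2\kappa n/p}\;\|P_n\|_{L_p(\omega)},\qquad 2\le p<\infty,
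$$
for all polynomials $P_n$ of degree at most $n$, in any number of variables, and all weights $\omega=e^{-V}$ with $\nabla^2V\le\kappa I$. For the Gaussian weight this confirms a conjecture of Eskenazis and Ivanisvili for every $p\ge2$. In the same range we prove the Gaussian form of the heat smoothing conjecture of Mendel and Naor. It yields a reverse Bernstein inequality, and a dimension-free Jackson inequality in $L_q$, $1<q\le2$. We also obtain weighted Bernstein inequalities for trigonometric polynomials of several variables.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Bernstein's inequality for trigonometric polynomials $T_n$ of degree at most $n$,
\begin{equation}\label{ber}
\|T_n'\|_{L_p(\omega)}\le C\,n\,\|T_n\|_{L_p(\omega)},\qquad
\|f\|_{L_p(\omega)}=\Big(\int|f|^p\omega\Big)^{1/p},
\end{equation}
is classical for $\omega\equiv1$. Mastroianni and Totik \cite{MT} proved it for all doubling weights, that is, those with $\int_{2I}\omega\le C\int_I\omega$ for every interval $I$. Responding to a question of Totik, Bondarenko and Tikhonov \cite{BT} established \eqref{ber} for a class of weights $\exp(-F(g(t)))$ with zeros of infinite order.

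On the real line the basic nondoubling weight is the Gaussian one. For algebraic polynomials $P_n$ of degree at most $n$, Freud \cite{Fr} proved
\begin{equation}\label{freud}
\|P_n'\|_{L_p(\gamma)}\le C(p)\sqrt n\,\|P_n\|_{L_p(\gamma)},
\end{equation}
together with the matching Jackson inequality.

Applied to one variable at a time, these results give constants that grow with the number $d$ of variables. We ask when this growth can be avoided. Let $\gamma=(2\pi)^{-d/2}e^{-|x|^2/2}$, and let $\PP_n$ be the space of polynomials on $\R^d$ of total degree at most $n$. All functions are complex-valued, and $|\nabla f|$ is the Euclidean length of the gradient. Eskenazis and Ivanisvili \cite{EI1} showed that
$$
\|\nabla P_n\|_{L_p(\gamma)}\le C(p)\,n^{\frac12+\frac1\pi\arctan\frac{|p-2|}{2\sqrt{p-1}}}\,\|P_n\|_{L_p(\gamma)},\qquad P_n\in\PP_n,
$$
with $C(p)$ independent of $d$. They conjectured that the exponent can be lowered to $1/2$, as in \eqref{freud}. The case of even integers $p$, when $P_n^{p/2}$ is again a polynomial, was settled by Kosov \cite{Ko}.

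We prove the conjecture for all real $p\ge2$. The only property of the Gaussian weight that we need is a one-sided bound on its curvature.

\begin{definition}
Let $\kappa>0$. A positive function $\omega=e^{-V}$ on $\R^d$ belongs to the class $\Sk$ if $V(x)-\kappa|x|^2/2$ is concave. For smooth $V$ this means $\nabla^2V\le\kappa I$.
\end{definition}

Neither convexity of $V$ nor a product structure is required.

\begin{examples}
1. The weight $\gamma$ and its convolution with any probability measure belong to $\mathcal S(1)$.

2. For $0<\alpha\le2$, the Freud-type weights $\exp(-\sum_j(1+x_j^2)^{\alpha/2})$ and $\exp(-(1+|x|^2)^{\alpha/2})$ belong to $\mathcal S(2)$.

3. If $u''\le1$ and $v''\le1$, then $\exp(-\sum_jv(x_j)-\sum_ju(x_{j+1}-x_j))$ belongs to $\mathcal S(5)$.
\end{examples}

Our main results are Theorems \ref{t1} and \ref{t2}.

\begin{theorem}\label{t1}
Let $2\le p<\infty$, and let $\omega\in\Sk$ have finite moments of all orders. Then, for every $P\in\PP_n$,
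\begin{equation}\label{main1}
\|\nabla P\|_{L_p(\omega)}\le e\sqrt{\frac{2\kappa n}{p}}\;\|P\|_{L_p(\omega)}
\end{equation}
and
\begin{equation}\label{main2}
\int_{\R^d}|P|^{p-2}|\nabla P|^2\omega\le\frac{2\kappa n}{p}\int_{\R^d}|P|^p\omega .
\end{equation}
\end{theorem}

For $\omega=\gamma$, $d\ge2$, and all $n$ and $p$, inequality \eqref{main2} is sharp, and \eqref{main1} is sharp up to the factor $e$; see Remark \ref{sharp}.

The second problem concerns functions without low frequencies. Let $L=x\cdot\nabla-\Delta$ be the Ornstein--Uhlenbeck operator, which multiplies Hermite polynomials of degree $k$ by $k$. We write $f\perp\PP_{n-1}$ if $\int fP\gamma=0$ for all $P\in\PP_{n-1}$. A question of Mendel and Naor \cite{MN} on the discrete cube, known as the heat smoothing conjecture, has the following Gaussian form: does
$$
\|e^{-\tau L}f\|_{L_p(\gamma)}\le e^{-c(p)n\tau}\|f\|_{L_p(\gamma)},\qquad f\perp\PP_{n-1},
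$$
hold with $c(p)>0$ independent of $d$ and $n$? Heilman, Mossel, and Oleszkiewicz \cite{HMO} treated $n=1$. Eskenazis and Ivanisvili \cite{EI3} proved the corresponding reverse Bernstein inequality for $d=1$, and for analytic polynomials in any dimension. For general $f$ and $p\ne2$, the dimension-free bounds known to us lose a power of $n$; see \cite{MN,EI2}.

\begin{theorem}\label{t2}
Let $2\le p<\infty$, $1/p+1/q=1$, $n\ge1$, and $\tau\ge0$.

{\bf (A)}. If $f\in L_p(\gamma)$ and $f\perp\PP_{n-1}$, then
\begin{equation}\label{heat}
\|e^{-\tau L}f\|_{L_p(\gamma)}\le\Big(1+\frac2p(e^{2\tau}-1)\Big)^{-n/2}\|f\|_{L_p(\gamma)}\le e^{-2n\tau/p}\|f\|_{L_p(\gamma)}.
\end{equation}

{\bf (B)}. If $P\in\PP_n$, then $\|LP\|_{L_p(\gamma)}\le2e\,n\,\|P\|_{L_p(\gamma)}$ and
$$
\|e^{\tau L}P\|_{L_p(\gamma)}\le\Big(1+\frac2q(e^{2\tau}-1)\Big)^{n/2}\|P\|_{L_p(\gamma)}.
$$
\end{theorem}

\begin{corollary}\label{c1}
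Let $p,q,n$ be as in Theorem \ref{t2}. Every polynomial $f\perp\PP_{n-1}$ satisfies
\begin{equation}\label{rev}
\|Lf\|_{L_p(\gamma)}\ge\frac{2n}p\|f\|_{L_p(\gamma)},\qquad
\|\nabla f\|_{L_p(\gamma)}\ge\sqrt{\frac{2n}{p(p-1)}}\,\|f\|_{L_p(\gamma)}.
\end{equation}
Every $g$ in the Sobolev space $W^{1,q}(\gamma)$ satisfies the Jackson inequality
\begin{equation}\label{jack}
\inf_{P\in\PP_{n-1}}\|g-P\|_{L_q(\gamma)}\le\sqrt{\frac{\pi p}{n}}\;\|\nabla g\|_{L_q(\gamma)}.
\end{equation}
\end{corollary}

The method of Theorem \ref{t1} also applies on $\T^d=(\R/2\pi\mathbb Z)^d$. There $T_n$ denotes a trigonometric polynomial with frequencies in the Euclidean ball of radius $n$.

\begin{theorem}\label{t3}
Let $2\le p<\infty$, and let $\omega=e^{-V}\in\Sk$ be periodic with $0\le V\le H$. Then
$$
\|\nabla T_n\|_{L_p(\omega)}\le4\big(n+\sqrt{\kappa H}\big)\|T_n\|_{L_p(\omega)}.
$$
\end{theorem}

As a consequence, for $p\ge2$, Bernstein's inequality for the weights $\exp(-F(g))$ of \cite{BT} extends to several variables, with two derivatives in place of analyticity (Corollary \ref{c2}).

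Both main theorems come from a three-circles principle. We spread the weight into $\C^d$ by the heat flow. For $p\ge2$, the logarithm of the $L_p$-norm of a polynomial is then convex in a suitable time variable. For $q\le2$ and the Gaussian weight, the same is true of the norm of a linear functional on the entire functions in $L_q$. In both cases the degree determines the slope at infinity, and convexity carries this information back to the real space.

The first convexity statement is a monotonicity formula of frequency type; compare \cite{Po}. The second is modelled on Berndtsson's proof \cite{Be} of the subharmonicity of Bergman kernels, and on the use of the weight $|h|^{q-2}$ by Berndtsson and P\u aun \cite{BP}. Their theorems do not apply directly, because our normalized weights are not jointly plurisubharmonic in space and time. The complex Gaussian measures that occur are those of \cite{DH}. The observation that holomorphic $L_2$ identities can survive for other exponents appears in Janson's work \cite{Ja} on hypercontractivity.

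We do not treat Theorems \ref{t1} and \ref{t2} for $p<2$, where \eqref{main2} is false, and we prove nothing about the discrete cube.

Section \ref{s2} contains the first convexity theorem. In Section \ref{s3} we deduce Theorems \ref{t1} and \ref{t3}. Section \ref{s4} contains the second convexity theorem and an approximation theorem for entire functions. Theorem \ref{t2} and Corollary \ref{c1} are proved in Section \ref{s5}.

The letter $C$ stands for auxiliary constants, which may change from line to line and may depend on $d$. None of them enters the inequalities stated above.

\section{Growth properties of weighted means}\label{s2}

We write $z=x+iy\in\C^d$ and $z\cdot w=\sum z_jw_j$. Let $\partial_j,\bar\partial_j$ be the Wirtinger derivatives and $\Lambda=\sum_j\partial_j\bar\partial_j$. Let $\zeta$ be a random vector with density $\pi^{-d}e^{-|\zeta|^2}$ on $\C^d$.

Two cases are treated together. In the first, $X=\R^d$, the weight $\omega\in\Sk$ has finite moments, and $f\ne0$ is an algebraic polynomial. In the second, $X=\T^d$, the weight $\omega\in\Sk$ is periodic, and $f\ne0$ is a trigonometric polynomial. Put
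$$
G(t)=\int_X\E\,|f(x+\sqrt t\,\zeta)|^p\,\omega(x)\,dx,\qquad t\ge0.
$$
For $t>0$ we have $G(t)=\int_{X+i\R^d}|f|^p\rho_t$, where
$$
\rho_t(z)=\omega_t(x)\,g_t(y),\qquad g_t(y)=(\pi t)^{-d/2}e^{-|y|^2/t},\qquad\omega_t=\omega*g_t .
$$
Note that $\partial_t\rho_t=\Lambda\rho_t$.

\begin{lemma}\label{l1}
We have $\nabla^2(-\log\omega_t)\le\frac{2\kappa}{2+\kappa t}\,I$.
\end{lemma}

\begin{proof}
Write $\omega=\psi\,e^{-\kappa|x|^2/2}$, where $\psi$ is log-convex. Completing the square gives
$$
\omega_t(x)=(\pi t)^{-d/2}e^{-\kappa|x|^2/(2+\kappa t)}\int_{\R^d}\psi\Big(\frac{2x}{2+\kappa t}+u\Big)e^{-(1/t+\kappa/2)|u|^2}du .
$$
By H\"older's inequality, the integral is log-convex in $x$.
\end{proof}

The next lemma is where the condition $p\ge2$ enters. For a polynomial $A$, let $\bar A$ be the polynomial with conjugate coefficients.

\begin{lemma}\label{l2}
Let $p\ge2$, $\epsilon>0$, and $\phi=(\epsilon+|f|^2)^{p/2}$. Then
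$$
A(\partial)\bar A(\bar\partial)\phi\,(z_0)\ge0
$$
for every $z_0\in\C^d$ and every polynomial $A$ of degree at most two.
\end{lemma}

\begin{proof}
Apply a constant unitary matrix to the vector $(\sqrt\epsilon,f)$ to write $\epsilon+|f|^2=|u|^2+|v|^2$, where $u,v$ are entire and $v(z_0)=0$. Put $s=p/2$. Near $z_0$,
$$
\phi=\sum_{k\ge0}\binom sk\,|u^{s-k}v^k|^2 .
$$
For $k\ge3$ the function $u^{s-k}v^k$ vanishes to third order at $z_0$. Hence
$$
A(\partial)\bar A(\bar\partial)\phi\,(z_0)=\sum_{k=0}^2\binom sk\big|A(\partial)(u^{s-k}v^k)(z_0)\big|^2 .
$$
The three binomial coefficients are nonnegative because $s\ge1$.
\end{proof}

\begin{theorem}\label{three}
If $p\ge2$, then $\log G(t)$ is a convex function of $\log(1+\kappa t)$ for $t\ge0$.
\end{theorem}

\begin{proof}
We may replace $|f|^p$ by the function $\phi$ of Lemma \ref{l2} and let $\epsilon\to0$ at the end. Since $G$ is continuous at zero, it is enough to consider $t>0$. Write $\rho=\rho_t=e^{-U}$ and $\phi_{j\bar k}=\partial_j\bar\partial_k\phi$. Then
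$$
G'=\int(\Lambda\phi)\rho,\qquad G''=\int(\Lambda^2\phi)\rho .
$$
The derivatives of $\phi$ grow polynomially in the first case, and at most exponentially in $y$ in the second. The derivatives of $\rho$ are integrable against such functions. So is $|\nabla U|^2\rho$, because $|\nabla\omega_t|^2/\omega_t\le\omega*(|\nabla g_t|^2/g_t)$. This justifies the integrations by parts below.

\medskip\noindent\underline{Step 1}. Put $\beta=1/(1+\kappa t)$ and
$$
Y_j=\partial_j+\beta\bar\partial_j,\qquad\bar Y_j=\bar\partial_j+\beta\partial_j,\qquad b_j=\bar Y_jU .
$$
We have $\bar Y_j\rho=-b_j\rho$ and $\bar Y_jY_k\rho=(b_j\bar b_k-\bar Y_jY_kU)\rho$. Hence, for every derivative $w$ of $\phi$,
\begin{equation}\label{ibp}
\begin{gathered}
\int b_jw\rho=\int(\bar Y_jw)\rho,\qquad\int\bar b_kw\rho=\int(Y_kw)\rho,\\
\int b_j\bar b_kw\rho=\int\big(\bar Y_jY_kw+w\,\bar Y_jY_kU\big)\rho .
\end{gathered}
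\end{equation}
Since $U=-\log\omega_t(x)+|y|^2/t+\text{const}$, Lemma \ref{l1} shows that the real symmetric matrix $(\bar Y_jY_kU)$ is bounded above by
\begin{equation}\label{curv}
\bigg(\Big(\frac{1+\beta}2\Big)^2\frac{2\kappa}{2+\kappa t}+\Big(\frac{1-\beta}2\Big)^2\frac2t\bigg)I=\frac{\kappa}{1+\kappa t}\,I .
\end{equation}

\medskip\noindent\underline{Step 2}. Let $\nu\in\R$. At each point $z$ apply Lemma \ref{l2} to
$$
A(\xi)=\sum_j\big(b_j(z)-\beta\xi_j\big)\xi_j-\nu .
$$
This gives
$$
\sum_{j,k}(b_j-\beta\partial_j)(\bar b_k-\beta\bar\partial_k)\phi_{j\bar k}-2\nu\Re\sum_j(b_j-\beta\partial_j)\partial_j\phi+\nu^2\phi\ge0,
$$
where the derivatives act on $\phi$ only. Integrate against $\rho$ and use \eqref{ibp}. Since $\bar Y_j-\beta\partial_j=\bar\partial_j$ and $Y_k-\beta\bar\partial_k=\partial_k$, we obtain
$$
G''+\int\sum_{j,k}(\bar Y_jY_kU)\,\phi_{j\bar k}\,\rho-2\nu G'+\nu^2G\ge0 .
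$$
The matrix $(\phi_{j\bar k})$ is positive semidefinite by Lemma \ref{l2}. Therefore, by \eqref{curv}, the integral is at most $\kappa G'/(1+\kappa t)$. Taking $\nu=G'/G$, we arrive at
$$
G''+\frac{\kappa}{1+\kappa t}\,G'\ge\frac{(G')^2}G .
$$
This says that $(1+\kappa t)G'/G$ is nondecreasing, which is the required convexity.
\end{proof}

\section{Weighted Bernstein inequality in $L_p$}\label{s3}

A bound on the growth of $G$ controls the whole gradient.

\begin{lemma}\label{l3}
If $M>0$ and $G(t)\le e^{Mt}G(0)$ for all $t>0$, then
$$
\|\nabla f\|_{L_p(\omega)}\le\frac{2e\sqrt M}{p}\,\|f\|_{L_p(\omega)}.
$$
\end{lemma}

\begin{proof}
Cauchy's formula gives
$$
\sqrt t\,\nabla f(x)\cdot\zeta=\frac1{2\pi}\int_0^{2\pi}f(x+\sqrt t\,e^{i\theta}\zeta)\,e^{-i\theta}d\theta .
$$
The vectors $\zeta$ and $e^{i\theta}\zeta$ have the same distribution, and
$$
\E|a\cdot\zeta|^p=\Gamma(1+p/2)|a|^p\ge(p/2e)^{p/2}|a|^p,\qquad a\in\C^d .
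$$
By Jensen's inequality, $(pt/2e)^{p/2}\|\nabla f\|^p_{L_p(\omega)}\le G(t)$. Now take $t=p/(2M)$.
\end{proof}

\subsection{Algebraic polynomials}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $f=P\ne0$ and $n\ge1$. Clearly $G(t)\le C(1+t)^{np/2}$. So the slope of the convex function in Theorem \ref{three} never exceeds $np/2$, and
\begin{equation}\label{growth}
G(t)\le(1+\kappa t)^{np/2}G(0),\qquad t\ge0.
\end{equation}
Lemma \ref{l3} with $M=\kappa np/2$ gives \eqref{main1}. Further, $|P|^p\in C^2(\C^d)$ and $\Lambda|P|^p=\frac{p^2}4|P|^{p-2}|\nabla P|^2$. Differentiating \eqref{growth} at $t=0$ gives \eqref{main2}.
\end{proof}

\begin{remark}\label{sharp}
Let $\omega=\gamma$, $Z=x_1+ix_2$, and $P=Z^n$. Then $|\nabla P|^2=2n^2|Z|^{2n-2}$ and $\int|Z|^{np}\gamma=np\int|Z|^{np-2}\gamma$. Thus \eqref{main2} is an equality, and H\"older's inequality gives $\|\nabla P\|_{L_p(\gamma)}\ge\sqrt{2n/p}\,\|P\|_{L_p(\gamma)}$.

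For $1<p<2$, inequality \eqref{main2} fails for $P=x_1$, because $\int|x_1|^{p-2}\gamma=(p-1)^{-1}\int|x_1|^p\gamma$.
\end{remark}

\subsection{Trigonometric polynomials}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $G_0$ be the function $G$ for $f=T_n$ and the weight $1$. This weight belongs to every class $\Sk$. Letting $\kappa\to0$ in Theorem \ref{three}, we see that $\log G_0$ is convex in $t$. Since $|T_n(z)|\le Ce^{n|y|}$, we have $G_0(t)\le C(\delta)\exp((1+\delta)p^2n^2t/4)$ for each $\delta>0$. Hence $G_0(t)\le e^{p^2n^2t/4}G_0(0)$, and therefore
$$
\log\frac{G(t)}{G(0)}\le H+\frac{p^2n^2t}4 .
$$
We use this directly for $t\ge1/\kappa$. For $t<1/\kappa$ we use it at $1/\kappa$ and apply Theorem \ref{three}. In both cases
$$
\log\frac{G(t)}{G(0)}\le\frac{t}{\log2}\Big(\kappa H+\frac{p^2n^2}4\Big).
$$
It remains to apply Lemma \ref{l3}, noting that $e/\sqrt{\log2}<4$.
\end{proof}

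We now allow zeros of infinite order. The constant in the next result may depend on $d$.

\begin{corollary}\label{c2}
Let $g\in C^2(\T^d)$ be real, with $|g|\le A$ and $\nabla g\ne0$ on $\{g=0\}$. Let $F$ be even, positive and $C^2$ on $(0,A]$, and suppose that
$$
A_2F(x)\le-xF'(x)\le A_1F(x),\qquad x^2F''(x)\le BF(x),\qquad 0<x\le A,
$$
where $A_1,A_2,B>0$. Then $\omega=\exp(-F(g))$ satisfies
$$
\|\nabla T_n\|_{L_p(\omega)}\le C(\omega,p)\,n\,\|T_n\|_{L_p(\omega)},\qquad2\le p<\infty .
$$
\end{corollary}

\begin{proof}
The spaces of polynomials are finite-dimensional, so we may assume that $n$ is large. As in \cite{BT}, we work at the scale $\epsilon$ given by $F(\epsilon)=Kn\epsilon$, where $K$ will be fixed below. Note that $\epsilon\to0$ as $n\to\infty$.

Put $V=\min\{F(g),F(\epsilon)\}$. This function is constant on $\{|g|<\epsilon\}$. On $\{|g|>\epsilon/2\}$ we have $\nabla^2(F(g))\le CF(\epsilon)\epsilon^{-2}I$. Concavity is a local property and is preserved by minima, so $e^{-V}\in\mathcal S(CF(\epsilon)\epsilon^{-2})$. Theorem \ref{t3} with $H=F(\epsilon)$ gives
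$$
\|\nabla T_n\|_{L_p(e^{-V})}\le C(1+K)\,n\,\|T_n\|_{L_p(e^{-V})}.
$$
Since $\omega\le e^{-V}\le\omega+e^{-F(\epsilon)}$, it remains to show that
\begin{equation}\label{remez}
e^{-F(\epsilon)}\int|T_n|^p\le C\int|T_n|^p\omega .
\end{equation}

We use Kovrijkine's inequality \cite{Kov} in its periodic form \cite{EV}: if a measurable set $E$ fills at least half of every coordinate cube of side $a\le2\pi$, then
$$
\int_{\T^d}|T_n|^p\le e^{C_0(1+an)}\int_E|T_n|^p,\qquad C_0=C_0(d,p).
$$
Take $E=\{|g|\ge2^{1/A_2}\epsilon\}$. On a small cube that meets the complement of $E$, some partial derivative of $g$ is bounded away from zero. Hence we can take $a=D\epsilon$, with $D$ independent of $n$ and $K$. On $E$ we have $\omega\ge e^{-F(\epsilon)/2}$. Thus \eqref{remez} holds with $K=2C_0D$.
\end{proof}

\section{Approximation of entire functions}\label{s4}

From now on the weight is Gaussian. For $r\ge1$ let $\gamma_r$ be the distribution of $x+\sqrt{r-1}\,\zeta$, where $x$ has density $\gamma$ and is independent of $\zeta$. For $r>1$ we use the same symbol for its density,
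$$
\gamma_r=\frac{e^{-U}}{\pi^d(r^2-1)^{d/2}},\qquad
U(z)=\frac{|x|^2}{r+1}+\frac{|y|^2}{r-1}=\frac{r|z|^2-\Re(z\cdot z)}{r^2-1}.
$$
We have $\partial_r\gamma_r=\Lambda\gamma_r$ and
\begin{equation}\label{U}
\bar\partial_jU=\frac{rz_j-\bar z_j}{r^2-1},\qquad
\partial_j\bar\partial_kU=\lambda\delta_{jk},\qquad\text{where }\lambda=\frac r{r^2-1}.
\end{equation}
Write $\|h\|_{q,r}=\|h\|_{L_q(\gamma_r)}$, and let $\mathcal H_r$ be the space of entire functions for which this norm is finite. In this section $1<q\le2$ and $1/p+1/q=1$. Our goal is the following counterpart of \eqref{growth}.

\begin{theorem}\label{walsh}
Let $f\perp\PP_{n-1}$ be a polynomial. Then, for $r>1$ and $h\in\mathcal H_r$,
$$
\Big|\int_{\R^d}fh\,\gamma\Big|\le r^{-n/2}\,\|f\|_{L_p(\gamma)}\|h\|_{q,r}.
$$
\end{theorem}

By duality, this means that $h$ can be approximated in $L_q(\gamma)$ by a polynomial of degree less than $n$ with error at most $r^{-n/2}\|h\|_{q,r}$.

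Fix a polynomial $f\ne0$ and put
$$
\ell(h)=\int_{\R^d}fh\,\gamma,\qquad m(r)=\inf\big\{\|h\|^q_{q,r}:\ h\in\mathcal H_r,\ \ell(h)=1\big\}.
$$

\subsection{The extremal function}

For fixed $z$, the function $U(w)-U(z)-\lambda|w-z|^2$ is the real part of a polynomial in $w$ vanishing at $z$. The sub-mean value property therefore gives
\begin{equation}\label{point}
|h(z)|^q\le(1-r^{-2})^{-d/2}\,e^{U(z)}\,\|h\|_{q,r}^q .
\end{equation}
On $\R^d$ we have $U/q=|x|^2/(q(r+1))$, and $q(r+1)>2$. Hence $\ell$ is bounded on $\mathcal H_r$.

Let $r_j\to r>1$, and let $\|h_j\|_{q,r_j}$ be bounded. By \eqref{point} and Montel's theorem, a subsequence converges locally uniformly to some $h$. Along it, $\ell(h_j)\to\ell(h)$ by dominated convergence. With Fatou's lemma this shows that $m(r)$ is attained, and that $m$ is positive and lower semicontinuous on $(1,\infty)$. An extremal function $h$ satisfies
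\begin{equation}\label{EL}
\int k\,|h|^{q-2}\bar h\,\gamma_r=m(r)\,\ell(k),\qquad k\in\mathcal H_r .
\end{equation}

We will use the reproducing operator
$$
\Pi g(z)=\Big(\frac{2\lambda}{\pi q}\Big)^d\int_{\C^d}\exp\Big\{\frac2q\big(U(z,w)-U(w)\big)\Big\}\,g(w)\,dw,
$$
where $dw$ is Lebesgue measure and
$$
U(z,w)=\frac{r\,z\cdot\bar w-(z\cdot z+\bar w\cdot\bar w)/2}{r^2-1}.
$$
Put $\tilde g=g\gamma_r^{1/q}$. Since $2\Re U(z,w)-U(z)-U(w)=-\lambda|z-w|^2$,
\begin{equation}\label{kernel}
|\widetilde{\Pi g}(z)|\le C\int e^{-\lambda|z-w|^2/q}\,|\tilde g(w)|\,dw .
\end{equation}
Thus $\Pi$ maps $L_q(\gamma_r)$ boundedly into $\mathcal H_r$. Moreover, $U(z,w)-U(w)+\lambda|w-z|^2$ is holomorphic in $w$ and vanishes at $w=z$. So $\Pi h=h$ for $h\in\mathcal H_r$ by the mean value property.

We also need two identities in the sense of distributions. Let $h\ne0$ and $h_1$ be entire, with $|h_1|^2|h|^{q-2}$ locally integrable. Then $|\nabla h|^2|h|^{q-2}$ is locally integrable, and
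\begin{equation}\label{distr}
\partial_j\bar\partial_k|h|^q=\frac{q^2}4|h|^{q-2}\,\partial_jh\,\overline{\partial_kh},\qquad
\bar\partial_j\big(|h|^{q-2}\bar h\,h_1\big)=\frac q2|h|^{q-2}\,\overline{\partial_jh}\,h_1 .
\end{equation}
Indeed, let $\psi(w)=(\epsilon+|w|^2)^{q/2}$. Then $\partial_j\bar\partial_k\psi(h)=\psi_{w\bar w}(h)\,\partial_jh\,\overline{\partial_kh}$ and $0\le\psi_{w\bar w}(h)\le|h|^{q-2}$. Let $\epsilon\to0$. Fatou's lemma gives the local integrability. Dominated convergence, applied to $\psi(h)$ and to $\psi_w(h)h_1$, then gives \eqref{distr}.

The next lemma is a decay estimate of the kind known for Bergman kernels; compare \cite{De}. Put $\langle z\rangle=(1+|z|^2)^{1/2}$.

\begin{lemma}\label{decay}
If $h$ is extremal for $m(r)$, then for some $\delta>0$
$$
\int e^{\delta|z|}\big(|h|^q+|h|^{q-2}|\nabla h|^2\big)\gamma_r<\infty .
$$
\end{lemma}

\begin{proof}
Let $0<\delta\le1$ and $\theta(z)=\exp(\delta\min\{|z|,R\})$. By \eqref{EL},
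$$
\int\theta|h|^q\gamma_r=\int\big(\theta\,\Pi h-\Pi(\theta h)\big)|h|^{q-2}\bar h\,\gamma_r+m(r)\,\ell\big(\Pi(\theta h)\big).
$$
We have
$$
|\theta(z)-\theta(w)|\le\delta|z-w|\,e^{|z-w|}\,\theta(z)^{1/p}\theta(w)^{1/q}.
$$
By the kernel bound in \eqref{kernel} and the inequalities of Young and H\"older, the first term on the right is at most $C\delta\int\theta|h|^q\gamma_r$ in modulus. Here $C$ does not depend on $\delta$ or $R$.

Also by \eqref{kernel}, $|\Pi(\theta h)(z)|\le Ce^{|z|+U(z)/q}$, so the second term is bounded uniformly in $R$. Choosing $\delta$ small and letting $R\to\infty$, we get $\int e^{\delta|z|}|h|^q\gamma_r<\infty$.

Finally, test the first identity in \eqref{distr}, with $j=k$, against $\chi(z/R)e^{\delta\langle z\rangle/2}\gamma_r$, where $\chi$ is a smooth cutoff. Letting $R\to\infty$ gives the gradient estimate with $\delta/2$ in place of $\delta$.
\end{proof}

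\subsection{Concavity}

We use H\"ormander's theorem \cite[Theorem 2.2.1$'$]{Ho} in the following form. Let $a>0$, and let $\varphi-a|z|^2$ be plurisubharmonic on $\C^d$ and not identically $-\infty$. Let $\sum g_k\,d\bar z_k$ be a $\bar\partial$-closed form with coefficients in $L_2(e^{-\varphi})$. Then there is a function $u$ with $\bar\partial_ku=g_k$ for all $k$ and
$$
\int|u|^2e^{-\varphi}\le\frac1a\int\sum_k|g_k|^2e^{-\varphi}.
$$

\begin{theorem}\label{concave}
The function $\log m(r)$ is concave in $\log r$ for $r>1$.
\end{theorem}

\begin{proof}
Fix $r>1$ and an extremal function $h$. Write
$$
(u,v)_h=\int u\,\bar v\,|h|^{q-2}\gamma_r,\qquad\|u\|_h^2=(u,u)_h,\qquad\|\nabla h\|_h^2=\sum_j\|\partial_jh\|_h^2 .
$$
Let $\mathcal M_\varepsilon$ denote the mean value over the circle $|\sigma|=\varepsilon$ in $\C$, and put $s=2\Re\sigma$. We will show that
\begin{equation}\label{super}
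\limsup_{\varepsilon\to0}\,\varepsilon^{-2}\big(\mathcal M_\varepsilon\log m(re^s)-\log m(r)\big)\le0 .
\end{equation}

\medskip\noindent\underline{Step 1}. We choose a direction $h_1$ in which to vary $h$. Put
$$
v=\sum_j\bar\partial_jU\,\partial_jh .
$$
By \eqref{U}, $\bar\partial_k(rv)=-\lambda\,\partial_kh$. Let $0<\eta<\min\{\lambda,\delta\}$, with $\delta$ from Lemma \ref{decay}, and set
$$
\varphi=U+(2-q)\log|h|-\eta\langle z\rangle .
$$
Since $q\le2$, the function $\varphi-(\lambda-\eta)|z|^2$ is plurisubharmonic. H\"ormander's theorem gives a solution of $\bar\partial u=\bar\partial(rv)$ with
$$
\int|u|^2e^{\eta\langle z\rangle}|h|^{q-2}\gamma_r\le\frac{\lambda^2}{\lambda-\eta}\int|\nabla h|^2e^{\eta\langle z\rangle}|h|^{q-2}\gamma_r .
$$
The function $h_1=u-rv$ is entire. By Lemma \ref{decay} and dominated convergence,
\begin{equation}\label{horm}
\|h_1+rv\|_h^2\le\lambda\|\nabla h\|_h^2+o(1)\qquad\text{as }\eta\to0 .
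\end{equation}
We now keep $\eta$ fixed. Since $|v|\le C|z||\nabla h|$, Lemma \ref{decay} and H\"older's inequality give
\begin{equation}\label{h1}
\int e^{\eta|z|}\big(|h_1|^2|h|^{q-2}+|h_1|^q\big)\gamma_r<\infty .
\end{equation}

\medskip\noindent\underline{Step 2}. The function $h_\sigma=h+\sigma h_1$ need not belong to $\mathcal H_{re^s}$, so we truncate it. For $|\sigma|=\varepsilon$ put
$$
R=\log^2(1/\varepsilon),\qquad k_\sigma=\Pi\big(\mathbf 1_{\{|z|\le R\}}h_\sigma\big).
$$
By Lemma \ref{decay} and \eqref{h1}, $\|k_\sigma-h_\sigma\|_{q,r}\le Ce^{-\eta R/q}=O(\varepsilon^3)$. Hence $\ell(k_\sigma)=1+\sigma\ell(h_1)+O(\varepsilon^3)$, and so
\begin{equation}\label{ell}
\mathcal M_\varepsilon\log|\ell(k_\sigma)|=O(\varepsilon^3).
\end{equation}

For $|z|>2R$, inequality \eqref{kernel} gives $|k_\sigma|^q\gamma_r\le CR^{2dq}e^{-\lambda|z|^2/4}$. Also, $\gamma_{re^s}\le e^{C\varepsilon\langle z\rangle^2}\gamma_r$ everywhere. So this region contributes $O(\varepsilon^3)$ to $\int|k_\sigma|^q\gamma_{re^s}$. For $|z|\le2R$, Taylor's formula gives
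$$
\gamma_{re^s}=\gamma_r+s\dot\gamma+\frac{s^2}2\ddot\gamma+O\big(\varepsilon^3\langle z\rangle^6\big)\gamma_r,
$$
where
$$
\dot\gamma=r\Lambda\gamma_r,\qquad\ddot\gamma=r\Lambda\gamma_r+r^2\Lambda^2\gamma_r .
$$
Using the exponential moments once more, we obtain
\begin{equation}\label{J}
J(\sigma):=\|k_\sigma\|^q_{q,re^s}=\int|h_\sigma|^q\Big(\gamma_r+s\dot\gamma+\frac{s^2}2\ddot\gamma\Big)+O(\varepsilon^3).
\end{equation}

\medskip\noindent\underline{Step 3}. Write $|1+w|^q=1+q\Re w+Q(w)$. Then $|Q(w)|\le C|w|^2$ on $\C$. The mean of $Q$ over $|w|=a$ is $q^2a^2/4+o(a^2)$ as $a\to0$. Apply this with $w=\sigma h_1/h$ in \eqref{J}. By \eqref{h1} and dominated convergence,
$$
\mathcal M_\varepsilon J=m(r)+\varepsilon^2(I_1+I_2+I_3)+o(\varepsilon^2),
$$
where
$$
I_1=\frac{q^2}4\|h_1\|_h^2,\qquad I_2=q\Re\int|h|^{q-2}\bar h\,h_1\dot\gamma,\qquad I_3=\int|h|^q\ddot\gamma .
$$

We evaluate $I_2$ and $I_3$ by \eqref{distr}. There are no terms at infinity, by Lemma \ref{decay} and \eqref{h1}. Since $\partial_j\gamma_r=-(\partial_jU)\gamma_r$,
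$$
I_2=\frac{q^2}2\,r\Re(h_1,v)_h .
$$
Next, $\int|h|^q\Lambda\gamma_r=\frac{q^2}4\|\nabla h\|_h^2$. Since $\bar\partial_j\partial_k\gamma_r=(\bar\partial_jU\,\partial_kU-\lambda\delta_{jk})\gamma_r$,
$$
\int|h|^q\Lambda^2\gamma_r=\sum_{j,k}\int\big(\partial_j\bar\partial_k|h|^q\big)\,\bar\partial_j\partial_k\gamma_r
=\frac{q^2}4\big(\|v\|_h^2-\lambda\|\nabla h\|_h^2\big).
$$
Collecting terms and using $r^2\lambda-r=\lambda$, we get
\begin{equation}\label{key}
I_1+I_2+I_3=\frac{q^2}4\Big(\|h_1+rv\|_h^2-\lambda\|\nabla h\|_h^2\Big).
\end{equation}

\medskip\noindent\underline{Step 4}. By definition, $m(re^s)\le J(\sigma)/|\ell(k_\sigma)|^q$. By \eqref{ell} and Jensen's inequality,
$$
\mathcal M_\varepsilon\log m(re^s)\le\log\mathcal M_\varepsilon J+O(\varepsilon^3).
$$
So the upper limit in \eqref{super} is at most $(I_1+I_2+I_3)/m(r)$. Letting $\eta\to0$ and using \eqref{horm} and \eqref{key}, we obtain \eqref{super}.

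Suppose now that $\Phi(t)=\log m(e^t)$ is not concave. Then on some interval $[a,b]\subset(0,\infty)$ it falls below its chord $l$. For small $\epsilon>0$, the lower semicontinuous function $\Phi(t)-l(t)+\epsilon(t-a)(b-t)$ attains a negative minimum at an interior point. At that point the upper limit in \eqref{super} is at least $2\epsilon$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{walsh}]
We first estimate $m(r)$ for $r\ge17$. Put $a=\sqrt{r-1}/2\ge2$. By \eqref{point},
$$
|h(wx)|\le C\,e^{|x|^2/4}\|h\|_{q,r},\qquad x\in\R^d,\quad w\in\C,\quad|w|\le a,
$$
with $C$ independent of $r$. Let $P\in\PP_{n-1}$ be the Taylor polynomial of $h$ at the origin. Cauchy's inequalities in the variable $w$ give
$$
|h(x)-P(x)|\le2C\,a^{-n}e^{|x|^2/4}\|h\|_{q,r}.
$$
Since $\ell(P)=0$, it follows that $m(r)\ge c\,r^{qn/2}$ for some $c>0$.

Thus $\log(m(r)r^{-qn/2})$ is concave in $\log r$ and bounded below as $r\to\infty$. Hence it is nondecreasing. By subharmonicity, $\|h\|_{L_q(\gamma)}\le\|h\|_{q,r_0}$ for every entire $h$ and $r_0>1$. So $m(r_0)\ge\|f\|_{L_p(\gamma)}^{-q}$ by H\"older's inequality. Therefore
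$$
m(r)\ge(r/r_0)^{qn/2}\,\|f\|_{L_p(\gamma)}^{-q},\qquad1<r_0<r .
$$
Letting $r_0\to1$ completes the proof.
\end{proof}

\section{Bernstein and Jackson inequalities with the Gaussian weight}\label{s5}

Let $2\le p<\infty$ and $1/p+1/q=1$. We compare the semigroup $e^{-\tau L}$ with the family $\gamma_r$ by differentiating along the semigroup, as is customary for hypercontractive estimates. Put $\theta=1-2/p$ and
$$
r_\pm(\tau)=1+(1\pm\theta)(e^{2\tau}-1).
$$
Note that $1-\theta=2/p$ and $1+\theta=2/q$.

\begin{lemma}\label{semi}
For every polynomial $g$ and $\tau\ge0$,
$$
\|e^{-\tau L}g\|_{q,r_-(\tau)}\le\|g\|_{L_q(\gamma)},\qquad
\|g\|_{L_p(\gamma)}\le\|e^{-\tau L}g\|_{p,r_+(\tau)} .
$$
\end{lemma}

\begin{proof}
Let $\alpha\in\{p,q\}$ and $\psi(w)=(\epsilon+|w|^2)^{\alpha/2}$. Direct differentiation gives
$$
|\psi_{ww}|\le|1-2/\alpha|\,\psi_{w\bar w}=\theta\,\psi_{w\bar w}.
$$
Put $h=e^{-\tau L}g$. On $\C^d$ we have $Lh=\sum_j(z_j\partial_jh-\partial_j^2h)$. By \eqref{U}, $(r\bar\partial_j+\partial_j)U=z_j$. Integration by parts therefore gives
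$$
\int\psi_w(h)\,Lh\;\gamma_r=\int\big(r\,\psi_{w\bar w}(h)|\nabla h|^2+\psi_{ww}(h)\,\nabla h\cdot\nabla h\big)\gamma_r .
$$
Together with $\partial_r\gamma_r=\Lambda\gamma_r$, this yields
$$
\frac d{d\tau}\int\psi(h)\,\gamma_{r(\tau)}
=\int\Big((r'-2r)\,\psi_{w\bar w}(h)|\nabla h|^2-2\Re\big(\psi_{ww}(h)\,\nabla h\cdot\nabla h\big)\Big)\gamma_r
$$
for $\tau>0$ and $r=r_\pm$. Since $r_\pm'-2r_\pm=\pm2\theta$, the derivative is nonpositive for $r_-$ and nonnegative for $r_+$. Integrate from $0$ to $\tau$ and let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
(A). Polynomials are dense in $L_p(\gamma)$, and the orthogonal projection onto $\PP_{n-1}$ is bounded on this space. So we may assume that $f$ is a polynomial. For $\tau>0$ and any polynomial $g$, Theorem \ref{walsh} and Lemma \ref{semi} give
$$
\Big|\int(e^{-\tau L}f)\,g\,\gamma\Big|=\Big|\int f\,(e^{-\tau L}g)\,\gamma\Big|\le r_-(\tau)^{-n/2}\,\|f\|_{L_p(\gamma)}\|g\|_{L_q(\gamma)} .
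$$
This is the first inequality in \eqref{heat}. The second follows from $r_-(\tau)\ge e^{4\tau/p}$, which holds by convexity of the exponential.

(B). For $\omega=\gamma$, inequality \eqref{growth} reads
\begin{equation}\label{gg}
\|P\|_{p,r}\le r^{n/2}\|P\|_{L_p(\gamma)},\qquad r\ge1.
\end{equation}
Lemma \ref{semi} with $g=e^{\tau L}P$ now gives the estimate of $e^{\tau L}P$.

To estimate $LP$, we use Mehler's formula with a complex parameter $w$:
$$
e^{wL}P(x)=\int P\big(e^wx+\sqrt{1-e^{2w}}\,y\big)\gamma(y)\,dy .
$$
Let $x,y$ be independent with density $\gamma$, and let $Z=e^wx+\sqrt{1-e^{2w}}\,y$. The coordinates of $Z$ are independent centered Gaussian variables with
$$
\E Z_j^2=1,\qquad\E|Z_j|^2=r:=|e^{2w}|+|1-e^{2w}|\le e^{4|w|}.
$$
So $Z$ has distribution $\gamma_r$. By Jensen's inequality and \eqref{gg},
$$
\|e^{wL}P\|_{L_p(\gamma)}\le e^{2n|w|}\|P\|_{L_p(\gamma)}.
$$
Cauchy's formula on the circle $|w|=1/(2n)$ gives $\|LP\|_{L_p(\gamma)}\le2en\|P\|_{L_p(\gamma)}$.
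\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Differentiating the $p$-th power of \eqref{heat} at $\tau=0$ and integrating by parts, we get
$$
\frac{2n}p\int|f|^p\gamma\le\Re\int|f|^{p-2}\bar f\,Lf\;\gamma\le(p-1)\int|f|^{p-2}|\nabla f|^2\gamma .
$$
Both inequalities in \eqref{rev} now follow from H\"older's inequality.

In \eqref{jack} we may assume that $g$ is a polynomial. By duality, the left-hand side is the supremum of $|\int fg\gamma|$ over polynomials $f\perp\PP_{n-1}$ with $\|f\|_{L_p(\gamma)}\le1$. Such an $f$ has mean zero, so
$$
\int fg\,\gamma=\int_0^\infty\!\!\int\nabla e^{-\tau L}f\cdot\nabla g\;\gamma\,dx\,d\tau .
$$
Mehler's formula and Bessel's inequality give the pointwise bound
$$
|\nabla e^{-tL}u|^2\le(e^{2t}-1)^{-1}e^{-tL}|u|^2 .
$$
Take $t=\tau/2$ and $u=e^{-\tau L/2}f$. Since $e^{-tL}$ is a contraction on $L_{p/2}(\gamma)$, \eqref{heat} yields
$$
\|\nabla e^{-\tau L}f\|_{L_p(\gamma)}\le\tau^{-1/2}e^{-n\tau/p}.
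$$
The integral of the right-hand side over $(0,\infty)$ equals $\sqrt{\pi p/n}$, and \eqref{jack} follows.
\end{proof}

\end{document}
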